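\documentclass[oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\OL}{\mathcal{O}_L}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\sst}{\mathrm{ss}}
\newcommand{\dist}{\mathrm{dist}}

\begin{document}

\title{On the triangles of an affine Deligne--Lusztig variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We stratify affine Deligne--Lusztig varieties by projecting their points on the building of the $\sigma$-centralizer $J$. For every unramified group, every minuscule $\mu$ and every $b$, each stratum of $X_\mu(b)$ is an affine space bundle over the semistable locus of a smooth projective Deligne--Lusztig variety, and we list the $J$-orbits of strata. There is a similar fibration for every relative position at every parahoric level. We also prove the parametrization of small cocharacters proposed by Shimada.
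\end{abstract}

\maketitle

\section{Introduction}

Let $\Phi$ be an isometry of a Euclidean space which has a fixed point, and let $\pi(x)$ be the fixed point nearest to $x$. The triangle $(\pi(x),x,\Phi x)$ is isosceles, and the points $x$ may be sorted according to its shape. This still makes sense in a Bruhat--Tits building. When $\Phi$ is a Frobenius, the vertices for which the base $[x,\Phi x]$ has a given vector length $\mu$ form an affine Deligne--Lusztig variety. Those with $\mu$ minuscule underlie the Rapoport--Zink spaces, and their geometry has been described only for special families of groups and cocharacters. We show that the triangles always cut them into smooth pieces, and we determine these pieces.

Let $F$ be a non-archimedean local field with uniformizer $\varpi$. Let $L$ be the completion of its maximal unramified extension, with ring of integers $\OL$, residue field $k$ and Frobenius $\sigma$. Varieties over $k$ are always taken \emph{up to perfection}. Let $G$ be a reductive group over $\mathcal{O}_F$ with a Borel pair $T\subset B$, roots $R\supset R^+$, Weyl group $W$, and half sum of positive roots $\rho$. We give $V=X_*(T)\otimes\mathbb{R}$ a scalar product invariant under $W$ and $\sigma$, and write $v^\diamond$ for the $\sigma$-average of $v$. We view $V$ as an apartment of the extended building $\cB$ of $G(L)$, in such a way that $G(\OL)$ fixes $0$ and $\varpi^\chi$ translates by $\chi$.

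For $b\in G(L)$, the operator $\Phi=b\sigma$ acts on $\cB$, and on $G(L)$ by $g\mapsto b\sigma(g)b^{-1}$. Put $J=G(L)^\Phi$. After a $\sigma$-conjugation \cite{Ko}, we may assume that $b$ is basic in the Levi factor of a standard parabolic subgroup $P=MN$, with a Newton point $\nu\in V^\sigma$ on which the roots of $N$ are \emph{negative}. Then $J\subset M(L)$, and $b$ is basic in $G$ exactly when $M=G$. Let $\cB_M=M(L)\cdot V$ be the building of $M(L)$ and $r:\cB\to\cB_M$ the $N(L)$-invariant retraction. The building of $J$ is the nonempty closed convex set
\[
\cB_b=\{y\in\cB_M:\Phi y=y+\nu\}.
\]
We denote by $\pi(x)$ the point of $\cB_b$ nearest to $r(x)$. For $y\in\cB_b$, let $\cM_y\subset M(L)$ be its parahoric subgroup. The reductive quotient $\sM_y$ of $\cM_y$ is a reductive group over $k$ with Frobenius $\Phi$. Put $H_y=N(L)\cM_y$ and $U_y=\ker(H_y\to\sM_y)$.

Let $K\subset G(L)$ be the parahoric subgroup of a point $x_0\in V^\sigma$. We apply $r$ and $\pi$ to the points of $\Fl=G(L)/K$ through $gK\mapsto gx_0$. For a finite set $A$ of $K$-double cosets with locally closed union, put
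\[
X_A(b)=\{x\in\Fl:\inv(x,\Phi x)\in A\},\qquad\inv(gK,g'K)=Kg^{-1}g'K.
\]
This is $X_\mu(b)$ when $x_0=0$ and $A=\{K\varpi^\mu K\}$. The \emph{strata} of $X_A(b)$ are the nonempty sets of the form
\[
Z=\{x\in X_A(b)\cap O:\pi(x)=y\},\qquad y\in\cB_b,\quad O\text{ an }H_y\text{-orbit in }\Fl.
\]
They are permuted by $J$. Given $y$, we write $\bar x$ for the vector from $y$ to $r(x)$ in the tangent cone of $\cB_M$ at $y$. The set $\cF=\{\bar x:x\in O\}$ is a flag variety of $\sM_y$. We will see that $\pi(x)=y$ if and only if $\bar x$ lies in the open semistable locus $\cF^\sst$, a period domain over a finite field in the sense of \cite{DOR}. For $Y\subset\cF$, put $Y^\sst=Y\cap\cF^\sst$.

Suppose that $\mu$ is dominant and minuscule. Let $\cW$ be the set of $\chi\in W\mu$ which have the same image as $b$ in $\pi_1(M)_\sigma$, and for which $\nu-\chi^\diamond$ is a nonnegative combination of positive coroots of $M$. For $\chi\in\cW$, the set
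\[
\Lambda_\chi=\{\lambda\in V:\lambda\text{ is }M\text{-dominant and }\lambda+\chi-\nu\in W_M\,\sigma\lambda\}
\]
is nonempty, closed and convex (Lemma~\ref{lem:fix}). Let $\lambda_\chi$ be its shortest vector, and put
\[
\cW^+=\{\chi\in\cW:\alpha(\chi)\geq0\text{ for all }\alpha\in R_M^+\text{ such that }\alpha(\lambda_\chi)=0\}.
\]

\begin{thm}\label{thm:main}
Let $\mu$ be minuscule and $b$ arbitrary.
\begin{enumerate}
\item The strata form a locally finite partition of $X_\mu(b)$ into smooth irreducible locally closed subvarieties. The stabilizer in $J$ of a stratum over $y$ is the parahoric subgroup $J_y=J\cap\cM_y$.
\item The $J$-orbits of strata are in natural bijection with $\cW^+$.
\item Let $Z$ be a stratum of index $\chi\in\cW^+$. Viewing $\cF$ as a variety of parabolic subgroups, put $Y=\{Q\in\cF:Q\cap\Phi Q\text{ is parabolic}\}$. This Deligne--Lusztig variety is smooth, projective and irreducible, and $x\mapsto\bar x$ is a Zariski locally trivial fibration $Z\to Y^\sst$ whose fibre is an affine space $\mathbb{A}^d$. Moreover
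\[
\dim Z=\langle\rho,\mu+\chi\rangle,\qquad\dim Y=\left|\{\alpha\in R_M:\alpha(\lambda_\chi)=0,\ \alpha(\chi)=1\}\right|.
\]
\item If $b$ is basic, the distance to $\cB_b$ is lower semicontinuous on $X_\mu(b)$, and the strata are the connected components of its level sets.
\end{enumerate}
\end{thm}

The group $\sM_y$, its Frobenius and the type of $\cF$ are computed from $\chi$ and $\lambda_\chi$ in \ref{ss:phi} and \ref{ss:normal}. Behind this theorem lies a statement valid at every level and for every relative position. It says that the Frobenius can be eliminated from the equations of the fibres above $\cF^\sst$.

\begin{thm}\label{thm:fib}
Let $K$, $A$ and $b$ be arbitrary. The strata form a locally finite partition of $X_A(b)$ into locally closed subvarieties. Let $Z$ be the stratum defined by $(y,O)$. For $x_1\in O$ and $x_2\in\Phi O$, consider the Deligne--Lusztig variety
\[
Y=\{\bar x:x\in O,\ (\bar x,\overline{\Phi x})\in\sM_y\cdot(\bar x_1,\bar x_2)\}\subset\cF .
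\]
Above $Y^\sst$, the map $Z\to\cF$ is a Zariski locally trivial fibration with (possibly empty) fibre
\[
C=\{x\in U_y\,x_2:\inv(x_1,x)\in A\}.
\]
\end{thm}

\begin{rem}
The varieties $Y$ form a finite partition of $\cF$, so this describes all of $Z$. Semistability is essential. Take $G=SL_2$, $b=1$, $\mu=0$, $y=0$, and let $O$ be the sphere of radius $2$ in the tree. Above a rational point of $\cF=\mathbb{P}^1$, the set $X_\mu(b)\cap O$ has as many points as the residue field of $F$, whereas $C$ has only one. Note also that we do not claim that the closure of a stratum is a union of strata.
\end{rem}

The set $\cW^+$ may be smaller than $\cW$, which has a meaning of its own. Suppose that $b$ lifts an element of the stabilizer $\Omega\simeq\pi_1(G)$ of the alcove $\fa=\{v:0<\alpha(v)<1\text{ for }\alpha\in R^+\}$ in $X_*(T)\rtimes W$, and has the same image as $\mu$ in $\pi_1(G)_\sigma$. Following \cite{Ni,Sh}, a cocharacter $v$ with $\Phi v-v\in W\mu$ is \emph{small} if every $\Phi$-orbit of walls of $\fa$ contains a wall which does not strictly separate $v$ from $\fa$. Let $\epsilon_v\in W$ be such that $\epsilon_v^{-1}(v-\fa)$ is dominant, and put $v^\flat=\epsilon_v^{-1}(\Phi v-v)$.

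\begin{thm}\label{thm:small}
The map $v\mapsto v^\flat$ is a bijection from the set of $\Omega^\sigma$-orbits of small cocharacters onto $\cW$.
\end{thm}

For $GSp_{2g}$, Theorem~\ref{thm:main} describes the Rapoport--Zink space which uniformizes the supersingular locus of the Siegel variety, in every genus. The orbits of strata are indexed by certain multisets of $g$ rational numbers (Proposition~\ref{prop:siegel}). The table lists them for $g=3,4,5$, leaving out $(0,\dots,0)$, whose strata are points.

\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|c|l|c|c||c|l|c|c|}
\hline
$g$ & multiset & $\dim Y$ & $d$ & $g$ & multiset & $\dim Y$ & $d$\\
\hline\hline
3 & $0,\pm\frac12$ & 1 & 0 & 5 & $0,0,0,\pm\frac12$ & 1 & 0\\
3 & $0,\pm1$ & 1 & 1 & 5 & $0,\pm\frac12,\pm\frac12$ & 3 & 0\\
4 & $0,0,\pm\frac12$ & 1 & 0 & 5 & $0,0,0,\pm1$ & 3 & 1\\
4 & $\pm\frac12,\pm\frac12$ & 3 & 0 & 5 & $0,\pm\frac12,\pm1$ & 2 & 2\\
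4 & $0,0,\pm1$ & 2 & 1 & 5 & $0,\pm1,\pm1$ & 2 & 3\\
4 & $\pm\frac12,\pm\frac32$ & 2 & 2 & 5 & $0,\pm\frac12,\pm\frac32$ & 2 & 3\\
 & & & & 5 & $0,\pm1,\pm2$ & 2 & 4\\
\hline
\end{tabular}
\end{center}

Our starting point is Cornut's note \cite{Co}, which mentions a stratification by triangles as its motivation, without defining it. The metric point of view on $\cB_b$ comes from \cite{CN}. The model for Theorem~\ref{thm:main} is the Bruhat--Tits stratification of \cite{VW,GH,GHN}, which exists in the fully Hodge--Newton decomposable cases. Beyond these, there were explicit descriptions for superbasic $b$ \cite{Vi,HV}, for $GU(2,n-2)$ \cite{FHI}, for Siegel varieties of genus $3$ and $4$ \cite{ST}, and in depth less than $2$ \cite{SV}. For $GL_n$ and certain non-basic $b$, Li \cite{Li} showed that the retraction to $M$ is an affine space bundle. In general, Deligne--Lusztig reduction \cite{He} cuts the varieties of Iwahori level into iterated fibrations, by a recursion which depends on choices. For basic $b$, Nie \cite{Ni} showed that $X_\mu(b)$ meets the Iwahori orbits along smooth varieties, which may be disconnected. The closest work is Shimada's \cite{Sh}, also for basic $b$. He shows that small cocharacters parametrize those strata of Chen and Viehmann \cite{CV} whose stabilizer is parahoric. These are smooth, of dimension $\langle\rho,\mu+v^\flat\rangle$, but in general they do not cover $X_\mu(b)$. He proposes Theorem~\ref{thm:small}, proves it for $GL_n$ and $GSp_{2n}$, and checks that the two sets have the same cardinality when $R$ is irreducible. Our proofs of the three theorems do not use the classification of root systems.

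\section{The linear case}

References for this section: \cite{Ke,DOR}.

\subsection{~}\label{ss:ss}

Let $\sM$ be a connected reductive group over $k$ with a Frobenius $\Phi$. Let $\cT$ be its vectorial Tits building. It is the union of the apartments $X_*(\mathsf{S})\otimes\mathbb{R}$ of the maximal tori $\mathsf{S}$, and any two of its points lie in a common apartment. The stabilizer of $\xi\in X_*(\mathsf{S})\otimes\mathbb{R}$ is the parabolic subgroup $Q_\xi$ whose roots satisfy $\alpha(\xi)\leq0$. For a representation $E$ of $\sM$, the sum $E_{\xi\leq c}$ of the weight spaces $E_\omega$ with $\omega(\xi)\leq c$ does not depend on $\mathsf{S}$. We define $E_{\xi<c}$ likewise.

Fix a scalar product on $\cT$ invariant under $\sM$ and $\Phi$. We say that $\xi$ is \emph{semistable} if $(\xi,\kappa)\leq0$ for all $\kappa\in\cT^\Phi$. In an orbit $\cF\simeq\sM/Q_\xi$, this defines an open subset $\cF^\sst$. Indeed, each $\kappa\in\cT^\Phi$ is fixed by one of the finitely many $\Phi$-stable Borel subgroups. The function $(-,\kappa)$ is constant on the Bruhat cells of this subgroup, and nonincreasing for the Bruhat order. So the complement of $\cF^\sst$ is a finite union of Schubert varieties.

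\subsection{~}

The next proof is Kempf's argument \cite{Ke}, used as in Totaro's proof of the tensor product theorem \cite{To}.

\begin{lem}\label{lem:kempf}
Let $E$ be a representation of $\sM$ with a compatible Frobenius $\Phi$. If $\xi$ is semistable, no proper $\Phi$-stable subspace of $E$ contains $E_{\xi\leq0}$.
\end{lem}

\begin{proof}
Otherwise $E_{\xi\leq0}$ lies in a $\Phi$-stable hyperplane $E'$. The set
\[
\Gamma=\{\kappa\in\cT:E_{\kappa<1}\subset E'\}
\]
is $\Phi$-stable, contains a positive multiple of $\xi$, and does not contain $0$. It meets an apartment along the polyhedron defined by $\omega(\kappa)\geq1$ for all $\omega$ such that $E_\omega\not\subset E'$. Up to conjugation there are finitely many such polyhedra, so $\Gamma$ has a point $\kappa$ of minimal norm. For $\kappa'\in\Gamma$, convexity in a common apartment gives $(\kappa',\kappa)\geq(\kappa,\kappa)>0$. Hence $\kappa$ is unique, so it is fixed by $\Phi$, and $(\xi,\kappa)>0$. This contradicts semistability.
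\end{proof}

\subsection{~}

The second lemma is a semilinear version of a fact from control theory: a controllable system can be made nilpotent by feedback.

\begin{lem}\label{lem:control}
Let $E$ be a finite dimensional $k$-vector space with a Frobenius $\Phi$, let $S$ be a variety, and let $D\subset E\times S$ be a subbundle. Suppose that $D(s_0)$ lies in no proper $\Phi$-stable subspace of $E$. Then on a neighbourhood of $s_0$ there is a trivial subbundle $E^\circ$, complementary to $D$, such that
\[
1-\Phi^{-1}:E^\circ(s)\longrightarrow E/D(s)
\]
is bijective for every $s$.
\end{lem}

\begin{proof}
Shrinking $S$ at each step, we build subbundles $D=D^0\subset\dots\subset D^m=E\times S$. If $D^{i-1}(s_0)\neq E$, this subspace is not $\Phi$-stable. So $D^{i-1}$ has a local section $f$ with $\Phi(f(s_0))\notin D^{i-1}(s_0)$. Put $e_i=\Phi\circ f$, and let $D^i$ be spanned by $D^{i-1}$ and $e_i$. Finally, let $E^\circ$ be spanned by $e_1,\dots,e_m$. Since $\Phi^{-1}(ke_i(s))\subset D^{i-1}(s)$, our map is given in the basis $(e_i(s))$ by
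\[
(a_i)_i\longmapsto\bigl(a_i+\text{a function of }a_{i+1},\dots,a_m\bigr)_i .
\]
It is therefore bijective.
\end{proof}

\section{The general case}

We prove Theorem~\ref{thm:fib}. References for this section: \cite{BT,KP} for buildings and Moy--Prasad filtrations, \cite[II.2.4]{BH} for convex projections, and \cite{Zh} for perfect varieties.

\subsection{~}\label{ss:cone}

Fix $y\in\cB_b$. After a $\sigma$-conjugation in $M(L)$, we may assume that $y\in V$. Let $\mathbf{u}_\alpha$ be the root subgroups of $G$ over $\OL$. With our conventions, $\mathbf{u}_\alpha(\varpi^n\OL)$ fixes $v\in V$ if and only if $\alpha(v)\leq n$.

The tangent cone $\cT_y$ of $\cB_M$ at $y$ is the vectorial Tits building of $\sM_y$, and $V$ is one of its apartments. The isometry $\Phi_0=\Phi-\nu$ of $\cB_M$ has fixed set $\cB_b$, and it induces the Frobenius of $\cT_y$. Two segments with the same direction at $y$ have a common initial segment, so $\cT_y^\Phi$ is the tangent cone of $\cB_b$. Now $y$ is the projection of $r(x)$ on the convex set $\cB_b$ exactly when $\bar x$ makes no acute angle with this cone. Thus
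\begin{equation}\label{eq:ss}
\pi(x)=y\iff\bar x\text{ is semistable}.
\end{equation}

The group $H_y$ is $\Phi$-stable. The map $x\mapsto\bar x$ is equivariant for $H_y\to\sM_y$, and $\overline{\Phi x}=\Phi\bar x+\nu$. So the set $Y$ of Theorem~\ref{thm:fib} is indeed a Deligne--Lusztig variety in the partial flag variety $\cF$. In particular it is smooth.

Since $\cM_y$ is transitive on the apartments of $\cB_M$ which contain $y$, we may move $(x_1,x_2)$ by $H_y$ and assume that $x_1$ lies over a point $y+\lambda$ of $V$. Its stabilizer in $\cM_y$ maps onto $Q_\lambda$, as one sees on the torus and the root subgroups. Hence the fibres of $O\to\cF$ are the $U_y$-orbits.

\subsection{~}\label{ss:MP}

For $v\in V$ and $c>0$, let $G_{v,c}$ be the Moy--Prasad subgroup of $G(L)$. It is generated by the congruence subgroup of level $\lceil c\rceil$ of $T(\OL)$ and the $\mathbf{u}_\alpha(\varpi^n\OL)$ with $n-\alpha(v)\geq c$. For $t\in\mathbb{Z}$, put
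\[
U^t_c=P(L)\cap G_{y+t\nu,c},\qquad U^t=\bigcup_{c>0}U^t_c,\qquad H^t=U^t\cM_y,\qquad O^t=H^tx_1 .
\]
If $b$ is basic, none of this depends on $t$. In general $\Phi(U^t_c)=U^{t+1}_c$. Since the roots of $N$ are negative on $\nu$, these groups increase with $t$, and each bounded subset of $H_y$ lies in some $H^t$. The orbit $O^t$ is a smooth locally closed subvariety of $\Fl$. The map $O^t\to\cF$ is smooth, and its fibres are the $U^t$-orbits.

Fix $t$, let $c_1<c_2<\cdots$ be the jumps of the filtration, and write $U_i=U^t_{c_i}$. These groups are normal in $H^t$, and $[U_1,U_i]\subset U_{i+1}$. The quotient
\[
U_i/U_{i+1}=E_i\oplus E_i'
\]
is a sum of two representations of $\sM_y$, coming respectively from $M$ and from $N$. The operator $\Phi^{-1}$ maps $U_i$ into itself. On $E_i$ it is the inverse of a Frobenius compatible with that of $\sM_y$. On $E_i'$ it is zero, because $N(L)\cap U^{t-1}_{c_i}\subset U_{i+1}$.

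The stabilizer of $x_1$ in $U_i$ is the product of its intersections with the torus and the root subgroups. Its image in $U_i/U_{i+1}$ is therefore a sum of weight spaces, and a weight $\alpha$ of $E_i$ occurs in it exactly when $\alpha(\lambda)\leq c_i$. Conjugating by $H^t$, we see that for any $x\in O^t$ the image of the stabilizer of $x$ in $U_i$ depends only on $\xi=\bar x$. It has the form
\begin{equation}\label{eq:D}
D_i(\xi)\oplus D_i'(\xi)\subset E_i\oplus E_i',\qquad D_i(\xi)=(E_i)_{\xi\leq c_i},
\end{equation}
where $D_i$ and $D_i'$ are equivariant subbundles on $\cF$.

\subsection{~}\label{ss:bound}

Suppose that $x=hx_1$ lies in $X_A(b)$, with $h\in H_y$. Then $\inv(x_1,h^{-1}\Phi(h)\Phi x_1)\in A$, so $h^{-1}\Phi(h)$ lies in a bounded subset of $H_y$ independent of $x$. Choose $t$ such that $H^{t+1}$ contains this subset. Then $h\in\Phi^{-1}(h)H^t$. If $h\in H^{t'}$ with $t'>t$, this gives $h\in H^{t'-1}$. Hence $h\in H^t$. Similarly, the elements $u\in U_y$ with $ux_2\in C$ form a bounded set. We may thus fix $t$ so large that
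\begin{equation}\label{eq:bound}
X_A(b)\cap O\subset O^t,\qquad x_2\in\Phi O^t,\qquad C\subset U^{t+1}x_2 .
\end{equation}
Together with \eqref{eq:ss} and \ref{ss:ss}, this shows that $Z$ is locally closed.

A bounded subset of $\Fl$ meets only finitely many strata. Indeed, $r$ and $\pi$ do not increase distances and the building $\cB_b$ is locally finite, so the points $y$ which occur lie in finitely many facets of $\cB_M$. The group $H_y$ depends only on the facet of $y$. Only finitely many of its orbits occur, since each has a point over a fixed bounded subset of $V$. Finally, the facet and the orbit determine $y$. For if $\pi(x)=y$ and $\pi(x')=y'$ lie in the same facet and $x'\in H_yx$, then
\[
\dist(r(x),y')=\dist(r(x'),y')\leq\dist(r(x'),y)=\dist(r(x),y),
\]
and so $y'=y$.

\subsection{~}

Choose $n$ such that $U_{n+1}$ fixes $x_1$. This normal subgroup then acts trivially on $O^t$. It also acts trivially on $\Phi O^t$, since $U_{n+1}\subset\Phi(U_{n+1})$.

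Let $\xi_0\in Y^\sst$. On an irreducible open neighbourhood $S$ of $\xi_0$ in $Y^\sst$, there is a morphism $g:S\to H^t/U_{n+1}$ such that
\begin{equation}\label{eq:g}
g(\xi)\cdot(\bar x_1,\bar x_2)=(\xi,\Phi\xi+\nu).
\end{equation}
To see this, note that the orbit of $\bar x_2$ under $Q_{\bar x_1}$ contains an open Bruhat cell, parametrized by a product of root subgroups. Combining this cell with the big cell of $\cF$, we get a section of $\sM_y\to\sM_y\cdot(\bar x_1,\bar x_2)$ over a nonempty open set. By translation there are sections near every point. In the same way, Teichm\"uller lifts on the big cell of $\sM_y$ give local sections of $H^t/U_{n+1}\to\sM_y$.

By \eqref{eq:D} and Lemma~\ref{lem:kempf}, no proper $\Phi$-stable subspace of $E_i$ contains $D_i(\xi_0)$. Apply Lemma~\ref{lem:control} to $D_i$, and take any local complement to $D_i'$. After shrinking $S$, we get trivial subbundles $E_i^\circ$ of $(E_i\oplus E_i')\times S$ for $i\leq n$, such that for all $\xi\in S$ the two maps
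\begin{equation}\label{eq:bij}
1\ \text{ and }\ 1-\Phi^{-1}:\quad E_i^\circ(\xi)\longrightarrow(E_i\oplus E_i')/(D_i(\xi)\oplus D_i'(\xi))
\end{equation}
are bijective.

\subsection{~}

Using Teichm\"uller lifts again, choose morphisms of varieties $\iota_i:U_i/U_{i+1}\to U_i/U_{n+1}$ which are sections of the projections and send $0$ to $1$. For $\xi\in S$ and $v=(v_i)\in\prod_iE_i^\circ(\xi)$, put
\begin{gather*}
u=\iota_1(v_1)\cdots\iota_n(v_n),\\
\theta_0(\xi,v)=u\,g(\xi)\,x_1,\qquad\theta_1(\xi,v)=\Phi^{-1}(u)^{-1}\,u\,g(\xi)\,x_1 .
\end{gather*}
These are two $S$-morphisms from some $S\times\mathbb{A}^m$ to the inverse image $O^t_S$ of $S$ in $O^t$.

Both are bijective. Indeed, fix $\xi$. The $U_{i+1}$-orbits of $\theta_0(\xi,v)$ and $\theta_1(\xi,v)$ depend only on $v_1,\dots,v_i$. By \eqref{eq:D}, the $U_{i+1}$-orbits inside a given $U_i$-orbit above $\xi$ form a torsor under the target of \eqref{eq:bij}. Since $U_i/U_{i+1}$ is central in $U_1/U_{i+1}$, changing the $i$-th coordinate from $0$ to $v_i$ translates the first orbit by $v_i$ and the second by $v_i-\Phi^{-1}v_i$. By induction on $i$, each map thus identifies $\prod_{j\leq i}E_j^\circ(\xi)$ with the set of $U_{i+1}$-orbits above $\xi$. The case $i=n$ is our claim.

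By Zariski's main theorem, a bijective morphism between smooth irreducible varieties is finite and radicial, hence an isomorphism after perfection. So $\theta=\theta_1\theta_0^{-1}$ is an automorphism of $O^t_S$ over $S$. By \eqref{eq:g}, the formula
\[
x\longmapsto(\bar x,x'),\qquad x'=g(\bar x)^{-1}\,\Phi(\theta(x))
\]
defines an isomorphism $O^t_S\simeq S\times U^{t+1}x_2$. For $x=\theta_0(\xi,v)$ we have $\Phi(\theta(x))=u^{-1}\Phi x$, so $u\,g(\xi)$ carries $(x_1,x')$ to $(x,\Phi x)$. Therefore
\[
\inv(x,\Phi x)=\inv(x_1,x').
\]
By \eqref{eq:ss} and \eqref{eq:bound}, our isomorphism identifies the part of $Z$ above $S$ with $S\times C$. This proves Theorem~\ref{thm:fib}.

\section{The minuscule case}

We prove parts (1) to (3) of Theorem~\ref{thm:main}. References for this section: \cite{Ko,BR}.

\subsection{~}\label{ss:type}

Now $K=G(\OL)$, and we identify $\Fl$ with the orbit of $0$ in $\cB$. Since $\mu$ is minuscule, $K$ acts on $K\cdot\mu$ through $G(k)$, and this orbit is a flag variety whose set of $T$-fixed points is $W\mu$. Recall that $\cM_y$ is the stabilizer of $y$ in the kernel of the Kottwitz map $M(L)\to\pi_1(M)$. In particular,
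\begin{equation}\label{eq:par}
\text{an element of }M(L)\text{ which fixes }y\text{ and a point of }M(L)\cdot0\text{ lies in }\cM_y .
\end{equation}

For an $M$-dominant $\lambda\in V$, put $R_\lambda=\{\alpha\in R_M:\alpha(\lambda)=0\}$. Let $\Delta_\lambda$ be its basis, $W_\lambda$ its Weyl group, and $P_\lambda=M_\lambda N_\lambda\subset P$ the corresponding standard parabolic subgroup of $G$. We say that $x\in X_\mu(b)$ has \emph{type} $(\lambda,\chi)$ if $\lambda$ is $M$-dominant, $\chi\in W\mu$ is $\Delta_\lambda$-dominant, and there is $p=nm\in N(L)M(L)$ such that
\[
px=0,\qquad m\pi(x)=-\lambda,\qquad p\Phi x=\chi .
\]
Every $x$ has exactly one type. Indeed, the first condition can be met by the Iwasawa decomposition, and it determines $p$ up to $P(\OL)$. The second can then be met for a unique $\lambda$, by the Cartan decomposition of $\cB_M$. The remaining freedom is a subgroup of $K$ whose image in $G(k)$ is $P_\lambda(k)$. Each orbit of $P_\lambda(k)$ in $K\cdot\mu$ contains a unique $\Delta_\lambda$-dominant element of $W\mu$.

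The type is invariant under $J$. Replacing $(b,x)$ by $(mb\sigma(m)^{-1},mx)$, we get $\pi(x)=-\lambda$, $r(x)=0$ and $\Phi(0)=\chi$. Then $b\in\varpi^\chi M(\OL)$ and $\Phi(-\lambda)=-\lambda+\nu$, so that
\begin{equation}\label{eq:adm}
\chi\equiv b\ \text{ in }\pi_1(M)_\sigma\qquad\text{and}\qquad\lambda+\chi-\nu\in W_M\,\sigma\lambda .
\end{equation}
We call \emph{admissible} any pair $(\lambda,\chi)$ which satisfies \eqref{eq:adm}, with $\lambda$ dominant for $M$ and $\chi\in W\mu$ dominant for $\Delta_\lambda$.

\subsection{~}\label{ss:phi}

Let $(\lambda,\chi)$ be admissible. There is a unique $\phi=w\sigma\in W_M\sigma$ such that
\[
\phi\lambda=\lambda+\chi-\nu\qquad\text{and}\qquad\phi(\Delta_\lambda)\subset R^+ .
\]
Put $R^\lambda=\{\alpha\in R_M:\alpha(\lambda)\in\mathbb{Z}\}$, and let $\Delta^\lambda$ be the basis of $R^\lambda\cap R^+$. The elements of $\Delta^\lambda$ which vanish on $\lambda$ are those of $\Delta_\lambda$. A positive root in $R^\lambda$ either lies in $R_\lambda$ or is at least $1$ on $\lambda$. As $\mu$ is minuscule, it follows that
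\begin{equation}\label{eq:dom}
\lambda+\chi'\text{ is }\Delta^\lambda\text{-dominant for every }\Delta_\lambda\text{-dominant }\chi'\in W\mu .
\end{equation}
In particular $\phi\lambda$ is $\Delta^\lambda$-dominant. The roots of $M$ are integral on $\phi\lambda-\lambda$, so $\phi$ preserves $R^\lambda$. If $\alpha\in R^\lambda$ and $\alpha(\lambda)>0$, then $\phi\alpha$ is positive on $\phi\lambda$, hence is a positive root. Since also $\phi(\Delta_\lambda)\subset R^+$, we conclude that $\phi$ permutes $\Delta^\lambda$. Put
\[
\Sigma=\bigcup_i\phi^i(\Delta_\lambda)\subset\Delta^\lambda,\qquad V_0=V^\phi\cap V^{W_\lambda}.
\]

\subsection{~}\label{ss:normal}

Let $x$ have type $(\lambda,\chi)$, normalize $(b,x)$ as in \ref{ss:type}, and put $y=-\lambda$. Choose once and for all a lift $\dot w\in M(\OL)$ of $w$, and put $b_1=\varpi^\chi\dot w$. Both $b\sigma$ and $b_1\sigma$ send $0$ to $\chi$ and $y$ to $y+\nu$. So $b_1b^{-1}\in\cM_y$ by \eqref{eq:par}. By Lang's theorem, $b$ and $b_1$ are $\sigma$-conjugate under $\cM_y$. Returning to the original pair $(b,x)$, we have found $m\in M(L)$ such that
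\[
mb\sigma(m)^{-1}=b_1,\qquad m\pi(x)=y,\qquad mx\in H_y\cdot0 .
\]
If $m'$ does the same for another point $x'$ of type $(\lambda,\chi)$, then $m'^{-1}m$ lies in $J$ and carries the stratum of $x$ to that of $x'$. Thus points of the same type lie in $J$-conjugate strata.

To study the stratum $Z$ of $x$, we may now assume that $b=b_1$, $\pi(x)=y=-\lambda$ and $O=H_y\cdot0$. The group $\sM_y$ then has maximal torus $T_k$ and root system $R^\lambda$, its Frobenius acts on $(V,\Delta^\lambda)$ by $\phi$, and $\cF$ is its flag variety of type $\Delta_\lambda$.

Clearly $J_y$ stabilizes $Z$. Conversely, if $j\in J$ stabilizes $Z$, then $jy=y$ and $j\cdot0\in O\cap\cB_M=\cM_y\cdot0$. So $j\in\cM_y$ by \eqref{eq:par}.

\subsection{~}\label{ss:fibre}

The root subgroups show that $P_\lambda(\OL)\subset H_y$ and $N_\lambda(\OL)\subset U_y$. We claim that
\begin{equation}\label{eq:rigid}
(H_y\cdot\chi)\cap(K\cdot\mu)=P_\lambda(\OL)\cdot\chi .
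\end{equation}
Indeed, each $P_\lambda(\OL)$-orbit in the left side contains a $\Delta_\lambda$-dominant $\chi'\in W\mu$. The vectors $\lambda+\chi$ and $\lambda+\chi'$ of $\cT_y$ are conjugate under $\sM_y$, and dominant by \eqref{eq:dom}. So they are equal. This is a form of the rigidity of triangles with a minuscule side \cite{Co}.

Since $\Phi O=H_y\cdot\chi$, it follows that $(x,\Phi x)$ is $H_y$-conjugate to $(0,\chi)$ for every $x\in Z$. So the type is constant on $Z$, and $Z$ lies above the single variety $Y$ attached to $(x_1,x_2)=(0,\chi)$. As $\lambda$ and $\phi\lambda$ are both $\Delta^\lambda$-dominant, $Y$ is the set of $\xi$ such that $Q_\xi$ and $\Phi Q_\xi$ contain a common Borel subgroup. It is closed in $\cF$, and
\[
\dim Y=\dim Q_\lambda/(Q_\lambda\cap Q_{\phi\lambda})=\left|\{\alpha\in R_\lambda:\alpha(\chi)=1\}\right| .
\]

We now compute the fibre $C=(U_y\cdot\chi)\cap(K\cdot\mu)$ of Theorem~\ref{thm:fib}. By \eqref{eq:rigid}, a point of $C$ has the form $nm\chi$ with $n\in N_\lambda(\OL)$ and $m\in M_\lambda(\OL)$. As $U_y$ acts trivially on $\cT_y$, the element $m$ fixes $\lambda+\chi\in\cT_y$. Its image in $M_\lambda(k)$ thus lies in the parabolic subgroup whose roots satisfy $\alpha(\chi)\leq0$, and $m\chi=\chi$. Therefore
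\[
C=N_\lambda(k)\cdot\chi\simeq\mathbb{A}^d,\qquad d=\left|\{\alpha\in R^+\setminus R_\lambda:\alpha(\chi)=1\}\right| .
\]
By Theorem~\ref{thm:fib}, $Z\to Y^\sst$ is a Zariski locally trivial fibration with fibre $\mathbb{A}^d$. So $Z$ is smooth, of dimension $|\{\alpha\in R^+:\alpha(\chi)=1\}|=\langle\rho,\mu+\chi\rangle$.

\subsection{~}\label{ss:f}

It remains to find the types which occur, and to prove irreducibility. For any $\chi\in W\mu$, the set $\Lambda_\chi$ is the fixed set of the map
\[
f(\lambda)=\sigma^{-1}(\lambda+\chi-\nu)^{\mathrm{dom}}
\]
from the $M$-dominant chamber to itself, where $v^{\mathrm{dom}}$ is the $M$-dominant element of $W_Mv$. This map does not increase distances, so $\Lambda_\chi$ is closed and convex. Fixed points of such maps were used in type $A$ in \cite{MTW}.

\begin{lem}\label{lem:fix}
The set $\Lambda_\chi$ is nonempty if and only if $\nu-\chi^\diamond$ is a nonnegative combination of positive coroots of $M$.
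\end{lem}

\begin{proof}
Put $\eta=\chi-\nu$. If $\lambda\in\Lambda_\chi$, then $\sigma\lambda-(\lambda+\eta)$ is such a combination, and so is its $\sigma$-average $-\eta^\diamond$.

For the converse, we approximate $f$ by contractions, as is customary. For $0<t<1$, let $\lambda_t$ be the fixed point of $tf$. Along some sequence $t\to1$, we have $\lambda_t+\eta=t^{-1}\psi\lambda_t$ with a constant $\psi\in W_M\sigma$. Write $\eta=\delta+\eta'$ with $\delta\in V^\psi$ and $\eta'\perp V^\psi$. Then
\[
\lambda_t=\tfrac{t}{1-t}\,\delta+(t^{-1}\psi-1)^{-1}\eta',
\]
and the second term converges. So $\delta=\lim(1-t)\lambda_t$ is $M$-dominant. The vector $\sigma\delta$ is also $M$-dominant, and it is $W_M$-conjugate to $\psi\delta=\delta$. Hence $\sigma\delta=\delta$ and
\[
(\delta,\delta)=(\eta,\delta)=(\eta^\diamond,\delta)\leq0 .
\]
Thus $\delta=0$, and $\lambda_t$ converges to a fixed point of $f$.
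\end{proof}

\subsection{~}

\begin{prop}\label{prop:types}
For an admissible pair $(\lambda,\chi)$, the following are equivalent.
\begin{enumerate}
\item[(a)] It is the type of a point of $X_\mu(b)$.
\item[(b)] The vector $\lambda$ is orthogonal to $V_0$.
\item[(c)] The vector $\lambda$ is the shortest vector of $\Lambda_\chi$.
\end{enumerate}
When they hold, $\Sigma=\Delta^\lambda$.
\end{prop}

\begin{proof}
(a)$\Rightarrow$(b). Use the normal form of \ref{ss:normal}, and take $g\in\sM_y$ with $g\lambda\in Y^\sst$. Let $\mathsf{Q}\supset Q_\lambda$ be the parabolic subgroup of type $\Sigma$; it is $\Phi$-stable. The group $g\mathsf{Q}g^{-1}$ and its image under $\Phi$ are conjugate and contain a common Borel subgroup, so they are equal. By Lang's theorem, $g\in\sM_y^\Phi\,\mathsf{Q}$. Since $\sM_y^\Phi$ preserves semistability and the unipotent radical of $\mathsf{Q}$ fixes $\lambda$, we may take $g$ in the Levi factor of $\mathsf{Q}$ containing $T_k$. Each $\delta\in V_0$ is fixed by this Levi factor and by $\Phi$. Hence $(\lambda,\pm\delta)=(g\lambda,\pm\delta)\leq0$.

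(b)$\Rightarrow$(a). Choose $\alpha_1,\dots,\alpha_l\in\Delta_\lambda$ representing the $\phi$-orbits in $\Sigma$, and let $c$ be the product of their reflections. We claim that $V^{\phi c}=V_0$. If $\phi cv=v$, then $cv-v$ is a combination of the $\alpha_i^\vee$ whose $\phi$-average is zero. So $cv=v$, and $\phi v=v$. As the $\alpha_i^\vee$ are independent, $cv=v$ forces $\alpha_i(v)=0$ for all $i$. Hence $v\in V_0$. The other inclusion is clear.

Write $\phi c=w'\sigma$ and $b'=\varpi^\chi\dot w'$. The operator $b'\sigma$ acts on $V$ by $v\mapsto\chi+\phi cv$, and it sends $-\lambda$ to $-\lambda+\nu$. So $b'$ has Newton point $\nu$ and is basic in $M$. Basic classes are determined by their image in $\pi_1(M)_\sigma$, so by \eqref{eq:adm} we may assume that $b=b'$. The convex projection $\cB_M\to V$ then commutes with $\Phi_0$. It therefore maps $\cB_b$ into $\cB_b\cap V=-\lambda+V_0$, and it does not increase the distance to $0$. By (b), $\pi(0)=-\lambda$. So $0$ has type $(\lambda,\chi)$.

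Assume (b), and let $\lambda^\phi$ be the $\phi$-average of $\lambda$. Its component orthogonal to $\Sigma^\vee$ lies in $V_0$, hence vanishes. Since $\lambda^\phi$ is $\Sigma$-dominant,
\begin{equation}\label{eq:cone}
\lambda^\phi\text{ is a nonnegative combination of }\Sigma^\vee .
\end{equation}
A root $\alpha\in\Delta^\lambda\setminus\Sigma$ would therefore satisfy $\alpha(\lambda^\phi)\leq0$, although all the $\phi^i\alpha$ are positive on $\lambda$. So $\Sigma=\Delta^\lambda$.

(b)$\Leftrightarrow$(c). We compute the cone $\Theta$ of vectors $\delta$ such that $\lambda+\varepsilon\delta\in\Lambda_\chi$ for small $\varepsilon>0$. The condition is that $\delta$ be $\Delta_\lambda$-dominant and that $\lambda+\varepsilon\phi^{-1}\delta\in W_M(\lambda+\varepsilon\delta)$. The latter means that $\phi^{-1}\delta\in W_\lambda\delta$. In that case $\delta-\phi^{-1}\delta$ is a nonnegative combination of $\Delta_\lambda^\vee$ whose $\phi$-average is zero. It vanishes, because $\phi$ permutes $\Delta^\lambda$. Thus
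\[
\Theta=\{\delta\in V^\phi:\alpha(\delta)\geq0\text{ for all }\alpha\in\Sigma\}.
\]
By convexity, (c) means that $(\lambda,\delta)\geq0$ for all $\delta\in\Theta$. This implies (b), since $V_0\subset\Theta$. Conversely it follows from \eqref{eq:cone}, since $(\lambda,\delta)=(\lambda^\phi,\delta)$ on $\Theta$.
\end{proof}

\subsection{~}

By Lemma~\ref{lem:fix} and Proposition~\ref{prop:types}, the types which occur are the pairs $(\lambda_\chi,\chi)$ with $\chi\in\cW^+$. By \ref{ss:normal} and \ref{ss:fibre}, they classify the $J$-orbits of strata. By \cite[Theorem 2]{BR}, the Deligne--Lusztig variety attached to the trivial relative position in a flag variety of type $I$ is irreducible if and only if no proper Frobenius-stable set of simple roots contains $I$. For $Y$, this is the equality $\Sigma=\Delta^\lambda$. So $Y$ and $Z$ are irreducible, and parts (1) to (3) of Theorem~\ref{thm:main} are proved.

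\begin{cor}
Every irreducible component of $X_\mu(b)$ contains a dense open stratum. It is therefore birational to the product of an affine space and a smooth projective Deligne--Lusztig variety. The dimension of $X_\mu(b)$ is the maximum of $\langle\rho,\mu+\chi\rangle$ on $\cW$, and the $J$-orbits of components of this dimension correspond to the elements of $\cW$ at which it is attained.
\end{cor}

\begin{proof}
By local finiteness, it suffices to show that these elements lie in $\cW^+$. Let $\chi\in\cW\setminus\cW^+$ and $\lambda=\lambda_\chi$, and let $\chi'$ be the $\Delta_\lambda$-dominant element of $W_\lambda\chi$. Then $\lambda\in\Lambda_{\chi'}$, so $\chi'\in\cW$ by Lemma~\ref{lem:fix}, and $\langle\rho,\chi'\rangle>\langle\rho,\chi\rangle$.
\end{proof}

The last sentence of the corollary is a form of the known dimension formula and of the Chen--Zhu conjecture, proved in \cite{HV,ZZ,Ni}.

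\section{The basic case}

Here $\mu$ is minuscule and $M=G$. References for this section: \cite{Ni,Sh}.

\subsection{~}

Let $Z$ be a stratum in the normal form of \ref{ss:normal}. Its points are at distance $\|\lambda\|$ from $\cB_b$. We claim that every $x\in\overline{Z}\setminus Z$ is strictly closer to $\cB_b$, where the closure is taken in $X_\mu(b)$.

If $x\in O$, then $\dist(x,y)=\|\lambda\|$ and $\pi(x)\neq y$, which proves the claim. Otherwise $x\in\overline{O}\setminus O$. Choose an alcove of $V$ whose closure contains $y$. The orbits of its Iwahori subgroup in $\Fl$ are indexed by $X_*(T)$. Their closure order is generated by the relations $sv<v$, where $s$ is the reflection in a wall which strictly separates $v$ from the alcove. If the wall contains $y$, the reflection does not change the $\cM_y$-orbit. If it does not, the reflection strictly decreases the distance to $y$. Hence $\dist(x,y)<\|\lambda\|$.

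By local finiteness, the sets $\{x\in X_\mu(b):\dist(x,\cB_b)\leq c\}$ are closed, and each stratum is open and closed in its level set. This completes the proof of Theorem~\ref{thm:main}.

\subsection{Remark}

It follows that $X_\mu(b)$ has a finite filtration by closed $J$-stable subsets whose successive differences are indexed by $\cW^+$. Their compactly supported cohomology groups are the representations $\text{c-Ind}_{J_y}^{J}\,H_c^{i-2d}(Y^\sst,\overline{\mathbb{Q}}_\ell)$. Moreover, the side $\lambda$ of the triangle alone determines the index $\chi$. Indeed, if $\chi,\chi'\in W\mu$ are such that $\lambda+\chi$ and $\lambda+\chi'$ are $W$-conjugate, then $\chi'\in W_\lambda\chi$ by \cite[Proposition 1]{Co}.

\subsection{~}\label{ss:dict}

We turn to Theorem~\ref{thm:small}. Alcoves are taken in $V$, so they are invariant under central translations. For $\chi\in W\mu$, the map $f$ of \ref{ss:f} sends dominant alcoves to dominant alcoves. If $f(\fc)=\fc$, there is a unique $w\in W$ with $\fc+\chi=w\sigma\fc$, and the affine map $\gamma(\lambda)=w\sigma\lambda-\chi$ stabilizes $\fc$. Every dominant alcove stable under $\gamma$ is fixed by $f$.

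The $\Omega^\sigma$-orbits of cocharacters $v$ with $v^\flat=\chi$ correspond bijectively to the alcoves fixed by $f$, through $\fc=\epsilon_v^{-1}(v-\fa)$. Indeed, $g=\varpi^v\epsilon_v$ sends $-\fc$ to $\fa$. So $g^{-1}\Phi g$ stabilizes $-\fc$, and it has the form $\varpi^\chi w\sigma$. This says that $\fc+\chi=w\sigma\fc$. Conversely, given a fixed alcove $\fc$, the elements $g\in X_*(T)\rtimes W$ which send $-\fc$ to $\fa$ form a torsor under $\Omega$, and they conjugate $\varpi^\chi w\sigma$ into $\Omega\sigma$. Since $\chi\equiv b$ in $\pi_1(G)_\sigma$, those which conjugate it to $\Phi$ form a torsor under $\Omega^\sigma$. We recover $v$ as $g(0)$.

In this dictionary, $v$ fails to be small exactly when all the walls in some $\gamma$-orbit of walls of $\fc$ strictly separate $\fc$ from $0$. Moreover, $\gamma+\nu$ is conjugate to $\Phi_0|_V$, which has finite order. So it fixes a point of $\fc$, and $\chi\in\cW$ by Lemma~\ref{lem:fix}. It remains to show that for each $\chi\in\cW$, exactly one fixed alcove corresponds to small cocharacters. We find it by a monotone iteration, in the spirit of the inversion of the sweep map in \cite{TW}.

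\subsection{~}

For adjacent dominant alcoves, write $\fc\to\fc'$ if their common wall separates $\fc'$ from $0$. This relation generates a partial order $\leq$ with least element $\fa$. A chain of arrows from $\fc$ to $\fc'$ crosses each wall between them exactly once, and no other wall. All these walls strictly separate $\fc'$ from $0$.

Suppose that $\fc\to\fc'$ across the wall $\alpha=n$, with $\alpha\in R^+$ and $n\geq1$. The alcoves $\fc+\chi$ and $\fc'+\chi$ are adjacent along the wall $\alpha=n+\alpha(\chi)$, and $n+\alpha(\chi)\geq0$ because $\chi$ is minuscule. If this integer is zero, then $f(\fc)=f(\fc')$. Otherwise the two translates lie in the same Weyl chamber, and $f(\fc)\to f(\fc')$. So $f$ preserves the order.

Let $\chi\in\cW$. The map $f$ has a fixed point and does not increase distances, so its orbits are bounded. The increasing sequence $f^i(\fa)$ is therefore stationary. Its limit $\fc_0$ is the least fixed alcove.

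Let $\fc\neq\fc_0$ be a fixed alcove. The image under $f$ of a chain from $\fc_0$ to $\fc$ has the same endpoints, so it has no repetition. Hence $\fc_0+\chi$ and $\fc+\chi$ lie in the same Weyl chamber, and the two alcoves have the same $\gamma$. The walls of $\fc$ which separate it from $\fc_0$ then form a nonempty $\gamma$-stable set, and they strictly separate $\fc$ from $0$. So $\fc$ does not correspond to a small cocharacter.

Suppose finally that all the walls in some $\gamma$-orbit of walls of $\fc_0$ strictly separate it from $0$. Let $a_i$ be the corresponding affine roots, positive on $\fc_0$ and negative at $0$. They do not exhaust an irreducible component of the affine diagram, since a positive combination of them would then be a positive constant. So their reflections generate a finite group, and its longest element carries $\fc_0$ to another $\gamma$-stable alcove $\fc'$. The walls between $\fc_0$ and $\fc'$ are defined by nonnegative combinations of the $a_i$, so they strictly separate $\fc_0$ from $0$. Thus $\fc'$ is dominant, it is fixed by $f$, and $\fc'<\fc_0$. This is a contradiction, and Theorem~\ref{thm:small} is proved.

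\section{The case of $C_g$}

Let $G=GSp_{2g}$, let $\mu$ be the standard minuscule cocharacter, and let $b$ be the basic class with the same image as $\mu$ in $\pi_1(G)$. For $F=\mathbb{Q}_p$, the variety $X_\mu(b)$ is the perfection of the reduced Rapoport--Zink space of principally polarized supersingular $p$-divisible groups of dimension $g$. References for this section: \cite{Zh,LO}.

\subsection{~}

A \emph{string} of a finite multiset of real numbers is a maximal progression $z,z+1,\dots,z+l$ in its support. We call the multiset \emph{balanced} if it is invariant under $z\mapsto-z$ and if the sum of each string, counted with multiplicities, is zero.

\begin{prop}\label{prop:siegel}
The $J$-orbits of strata of $X_\mu(b)$ correspond to the balanced multisets $\{z_1,\dots,z_g\}$. Each stratum in the corresponding orbit is an $\mathbb{A}^d$-bundle over $Y^\sst$, with
\[
\dim Y=\left|\{i\leq j:z_i+z_j=1\}\right|\qquad\text{and}\qquad d=\left|\{i\leq j:z_i+z_j>1\}\right| .
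\]
\end{prop}

For instance, $z_i=\frac{g+1}{2}-i$ gives $\dim Y=\lfloor g/2\rfloor$ and $\dim Y+d=\lfloor g^2/4\rfloor$, which is the dimension of the supersingular locus \cite{LO}. For $g=4$, the sets $\cW^+$ and $\cW$ have five and six elements.

\subsection{~}

We prove the proposition. The central line of $V$ lies in $V_0$, so by Proposition~\ref{prop:types} we may restrict to vectors $\lambda$ in the span of the coroots. This span contains $\eta=\chi-\nu$. On it, the weights of the standard representation are $\pm\omega_1,\dots,\pm\omega_g$, where we choose the signs so that $\omega_i(\eta)=\frac12$. Put $z_i=2\omega_i(\lambda)+\frac12$. The multiset of the $z_i$ classifies the $W$-orbit of $(\lambda,\chi)$, and each orbit contains exactly one pair satisfying the dominance conditions of \ref{ss:type}. Let $m(z)$ be the multiplicity of $z$.

Draw each weight $\omega$ as an arrow from $2\omega(\lambda)$ to $2\omega(\lambda+\eta)$. There are $m(z)$ arrows from $z-\frac12$ to $z+\frac12$, and $m(-z)$ in the opposite direction. We have $\lambda+\eta\in W\lambda$ if and only if as many arrows leave each point as enter it. This says that the function $m(z)-m(-z)$ has period $1$. Having finite support, it must then vanish. So the admissible pairs correspond to the symmetric multisets.

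The group $W_\lambda$ permutes transitively the arrows with a given source, and $\phi^{-1}$ sends each arrow to one which starts at its target. The orbits on the weights of the group generated by $W_\lambda$ and $\phi$ are therefore the connected components of our graph, and these correspond to the strings. Condition (b) of Proposition~\ref{prop:types} says that the average of $\lambda$ under this group is zero, that is, that $\sum\omega(\lambda)=0$ over each orbit. This sum equals $\sum m(z)z$ over the corresponding string. So the types correspond to the balanced multisets.

Finally, the roots which equal $1$ on $\chi$ are the $\omega_i+\omega_j$ with $i\leq j$, and their value on $\lambda$ is $\frac12(z_i+z_j-1)$. The formulas for $\dim Y$ and $d$ now follow from \ref{ss:fibre}.

\end{document}
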